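\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}
\title{Multiple commutators, angles between groups and Banach property (T) for all spaces of nontrivial type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}. We bound the angle between two subgroups in an arbitrary Banach space of nontrivial type, assuming that their commutators can be written as commutators in many independent ways. We deduce that for every class of spaces of uniformly nontrivial type there is $n_0$ such that $St_n(R)$ has robust Banach property (T), and the fixed point property, for all $n\geq n_0$ and all finitely generated rings $R$, commutative or not. We also construct bounded generating sets that make the symmetric groups, the alternating groups and the classical groups of growing rank into expanders with respect to all spaces of nontrivial type at once.

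\section{Introduction}

Lafforgue \cite{La1,La2} proved that $SL_3$ over a non-archimedean local field has strong Banach property (T) with respect to all Banach spaces of nontrivial type. Oppenheim \cite{Op1} introduced a weaker property with the same applications, in order to treat groups that are not lattices. We start by recalling both notions for a finitely generated group $G$ with word length $|\cdot|$.

For a class $\E$ of Banach spaces, $s>0$ and $C\geq1$, let $\mathcal F(\E,s,C)$ consist of the representations $\pi$ of $G$ on spaces $X\in\E$ with $\|\pi(g)\|\leq Ce^{s|g|}$ for all $g$.

\begin{definition}
$G$ has a Kazhdan projection for $\mathcal F(\E,s,C)$ if there are symmetric, finitely supported real functions $f_j$ on $G$, each of sum $1$, such that $\pi(f_j)$ converges in norm to a projection on the invariant vectors, uniformly over $\pi\in\mathcal F(\E,s,C)$. The group has robust Banach property (T) with respect to $\E$ if this holds for $C=1$ and some $s>0$.
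\end{definition}

Strong Banach property (T) asks for one $s>0$ that works for every $C$.

The main examples of \cite{Op1} are Steinberg groups over $\F_q[t_1,\dots,t_m]$ and $\F_q\langle t_1,\dots,t_m\rangle$. They are treated by estimating the angle between the two generating subgroups of the Heisenberg group over $\F_q$. That estimate needs a large prime $q$. It covers the spaces of type $p_1$ and cotype $p_2$ with $\frac1{p_1}-\frac1{p_2}<\frac14$, and the spaces derived from these by interpolation and similar operations.

Our main point is that a Heisenberg group of large \emph{dimension} has a nearly right angle in every space of nontrivial type, whatever the coefficient ring. Thus, at the price of a large rank, both the restriction on the ring and the restriction on the space disappear.

\subsection{Robust property (T) and fixed point property}

Let $\T(p,\tau)$ be the class of Banach spaces of type $p>1$ with constant at most $\tau$. It may contain non-reflexive spaces \cite{PX}. All rings are associative and unital.

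\begin{theorem}\label{thmA}
For every $1<p\leq2$ and $\tau\geq1$ there is $n_0=n_0(p,\tau)$ with the following property. For every finitely generated ring $R$ and every $n\geq n_0$, the groups $St_n(R)$ and $EL_n(R)$ have robust Banach property (T) with respect to $\T(p,\tau)$, and all their affine isometric actions on spaces in $\T(p,\tau)$ have a fixed point.
\end{theorem}

The bound $n_0$ does not depend on the ring or on its number of generators. In particular the theorem covers the noncommutative universal lattices $EL_n(\Z\langle t_1,\dots,t_m\rangle)$. For rings that contain large matrix rings, a single group works for all spaces.

\begin{theorem}\label{thmB}
Let $R$ be a finitely generated ring which is a ring of $k\times k$ matrices over some ring, for infinitely many $k$. Let $n\geq3$. Then $EL_n(R)$ has the fixed point property on every Banach space of nontrivial type. Moreover, for all $p,\tau,C$ there is $s>0$ such that $EL_n(R)$ has a Kazhdan projection for $\mathcal F(\T(p,\tau),s,C)$.
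\end{theorem}

An example is the crossed product $M_2(\Z)^{\otimes\Z}\rtimes\Z$. Some assumption on the spaces is needed for a Kazhdan projection: an infinite group $G$ has none on $\ell_1(G)$.

\subsection{Expander graphs}

Kassabov \cite{Ka2} showed that the symmetric groups can be made into expanders. The same holds for the classical groups \cite{Ka1,KLN}. We prove this with values in any space of nontrivial type.

\begin{theorem}\label{thmC}
There is an absolute constant $d$, and there are symmetric generating sets $S_G$ with $|S_G|\leq d$ of the groups $G=\Alt(N)$, $G=\Sym(N)$ and of the finite simple classical groups $G$, with the following property. For every Banach space $X$ of nontrivial type there are $K$ and $\ell_0$ such that
\begin{equation}\label{poincare}
\frac1{|G|}\sum_{x,y\in G}\|\phi(x)-\phi(y)\|^2\leq K\sum_{x\in G}\sum_{s\in S_G}\|\phi(xs)-\phi(x)\|^2
\end{equation}
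for all $\phi:G\to X$, whenever $G$ is alternating, symmetric, or classical of rank at least $\ell_0$.
\end{theorem}

The sets $S_G$ do not depend on $X$, and the fields are arbitrary. By the usual argument (see the appendix of \cite{Op1}), the Cayley graphs of any sequence of these groups with degree or rank tending to infinity do not coarsely embed in any space of nontrivial type. In particular they are super-expanders in the sense of \cite{MN}. The proof uses no character estimates, and so it also gives a short new proof of Kassabov's theorem.

\subsection{Earlier work}

Property (T) for $St_n(R)$, $n\geq3$, is due to Ershov and Jaikin-Zapirain \cite{EJ}. Sauer and Schesler \cite{SS} recently gave a different proof for $EL_n(R)$ in large rank. For noncommutative $R$ and $n\geq4$, Mimura \cite{Mi} proved the fixed point property of $EL_n(R)$ on commutative and noncommutative $L^p$ spaces. He also raised the problem of constructing super-expanders from finite simple groups of Lie type. For commutative $R$ and $n\geq3$, Oppenheim \cite{Op2,Op3} proved the fixed point property on all uniformly convex spaces, which gives super-expanders from groups of bounded rank. All spaces of nontrivial type were reached for higher rank lattices over non-archimedean fields \cite{La2,Sa2}, and recently for $SL_3(\mathbb R)$ and its lattices by Yao \cite{Ya}. We know of no earlier proof of Theorem \ref{thmA} or Theorem \ref{thmC}.

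We borrow several ideas. Generating a group by three abelian subgroups at nearly right angles comes from \cite{DJ,EJ,Op1}. Multiplying a fixed gain over many independent blocks is modelled on \cite{La2}. Averaging over nested boxes in an integer Heisenberg group comes from \cite{Op2}. Letting the rank depend on the space appears in \cite{LMS}. Products of matrix rings are used as in \cite{Ka1,Ka2}, and alternating groups are generated by polynomial maps as in \cite{CK}. The new ingredient is the estimate of Section \ref{sec3}, which uses only the definition of type.

\begin{remark}
Our results fall short of strong Banach property (T), because $s$ depends on $C$ in Theorem \ref{thmB}. We also do not know whether $n_0$ in Theorem \ref{thmA} can be taken independent of $p$ and $\tau$. Theorem \ref{thmC} says nothing about groups of bounded rank.
\end{remark}

\noindent\textbf{Structure of this paper.} Section 2 fixes notation. Section 3 contains the basic estimate and its consequence for angles. Theorems \ref{thmA} and \ref{thmB} are proved in Section 4, and Theorem \ref{thmC} in Section 5. The appendix passes from a contraction property to Kazhdan projections.

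\section{Background}

\subsection{Type}
For $1<p\leq2$ and $\tau\geq1$, a real or complex Banach space $X$ belongs to $\T(p,\tau)$ if
$$\Big(\mathbb E\Big\|\sum_i\varepsilon_iv_i\Big\|^2\Big)^{1/2}\leq\tau\Big(\sum_i\|v_i\|^p\Big)^{1/p}$$
for all finite families $v_i\in X$, where the $\varepsilon_i$ are independent uniform signs. This class is closed under $\ell_2$-sums and ultraproducts. From now on we fix $\E=\T(p,\tau)$ and put
$$h=\lceil(8\tau)^{p/(p-1)}\rceil,\qquad\text{so that}\qquad2\tau h^{\frac1p-1}\leq\tfrac14.$$

\subsection{The group ring and affine actions}
For $\mu\in\mathbb R[G]$, let $\|\mu\|_\E$ be the supremum of $\|\pi(\mu)\|$ over all isometric linear representations $\pi$ on spaces in $\E$. This seminorm is submultiplicative and at most $\|\mu\|_1$. For a finite subgroup $A$, let $P_A\in\mathbb R[G]$ be the uniform probability measure on $A$.

Given an affine isometric action with linear part $\pi$, write $\mu v=\sum_g\mu(g)\,gv$. If $\mu$ has sum zero, then $(\nu\mu)v=\pi(\nu)(\mu v)$ for all $\nu\in\mathbb R[G]$, and
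\begin{equation}\label{trivial}
\|\mu v\|\leq\|\mu\|_1\max_{g\in\operatorname{supp}\mu}\|gv-v\|.
\end{equation}
For a finite set $S\subset G$ we put $\delta_S(v)=\max_{g\in S}\|gv-v\|$.

\subsection{Angles and averaged projections}
For subgroups $A,B$ of a finite group, put
$$\cos_\E(A,B)=\max\{\|P_AP_B-P_{\langle A,B\rangle}\|_\E,\ \|P_BP_A-P_{\langle A,B\rangle}\|_\E\}.$$
This bounds the cosine of the angle between the two projections, as defined in \cite{Op1}. We need the following case of the convergence criterion of \cite[Section 3]{Op1}.

\begin{theorem}[Oppenheim]\label{angle}
There are absolute constants $C_0$ and $\rho<1$ with the following property. Let a finite group $G$ be generated by subgroups $K_1,K_2,K_3$ with $\cos_\E(K_i,K_j)\leq\frac1{26}$ for $i\neq j$. Then $T=\frac13(P_{K_1}+P_{K_2}+P_{K_3})$ satisfies $\|T^j-P_G\|_\E\leq C_0\rho^j$ for all $j\geq0$.
\end{theorem}

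\subsection{Steinberg groups}
We write $[a,b]=aba^{-1}b^{-1}$. The group $St_n(R)$ has generators $x_{ij}(y)$, for $1\leq i\neq j\leq n$ and $y\in R$. Its relations are $x_{ij}(y)x_{ij}(y')=x_{ij}(y+y')$ and
$$[x_{ij}(y),x_{kl}(y')]=\begin{cases}1&j\neq k,\ i\neq l,\\x_{il}(yy')&j=k,\ i\neq l.\end{cases}$$
It maps onto the group $EL_n(R)$ generated by the elementary matrices $e_{ij}(y)$. Note that
\begin{equation}\label{morita}
EL_n(M_k(R))=EL_{nk}(R)\qquad(n\geq2).
\end{equation}
Indeed, an elementary matrix whose entry lies in a diagonal block is a commutator of two whose entries do not.

\section{Multiple commutators in a Banach space}\label{sec3}

\begin{definition}
Let $A,B$ be abelian subgroups of a group $G$. An element $z\in G$ is a $k$-fold commutator of $(A,B)$ if there are $a_1,\dots,a_k\in A$ and $b_1,\dots,b_k\in B$, all commuting with $z$, such that
$$b_ia_i=a_ib_iz\quad\text{for all }i,\qquad b_ja_i=a_ib_j\quad\text{for }i\neq j.$$
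\end{definition}

Replacing each $b_i$ by its inverse shows that the definition is symmetric in $A$ and $B$. For commuting elements $g_1,\dots,g_k$ and $L\in\mathbb N$, let $U_L(g_1,\dots,g_k)$ be the law of $g_1^{n_1}\cdots g_k^{n_k}$, where the $n_i$ are independent and uniform in $\{0,\dots,L-1\}$.

We proceed in two steps. The first gains a factor $\frac12$ from $h$ pairs $(a_i,b_i)$, and the second multiplies these gains.

\begin{lemma}\label{oneblock}
Let $z$ be an $h$-fold commutator, let $M\geq1$ and $L\geq16(1+hM)$. Put $\alpha=U_L(a_1,\dots,a_h)$ and $\beta=U_L(b_1,\dots,b_h)$. Then $\|\alpha(1-z^m)\beta\|_\E\leq\frac12$ for $0\leq m\leq M$.
\end{lemma}

\begin{proof}
For $\varepsilon\in\{\pm1\}^h$ let $b_\varepsilon=\prod_{j:\varepsilon_j=1}b_j^m$. Put $z_{\varepsilon,i}=z^m$ if $\varepsilon_i=1$, and $z_{\varepsilon,i}=1$ otherwise. Then $b_\varepsilon a_i=a_iz_{\varepsilon,i}b_\varepsilon$. Since $\|\alpha a_i-\alpha\|_1\leq2/L$ and $\|b_\varepsilon\beta-\beta\|_1\leq2hM/L$, we get
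$$\|\alpha b_\varepsilon a_i\beta-\alpha z_{\varepsilon,i}\beta\|_1\leq\tfrac18.$$
Also $\mathbb E\,\varepsilon_iz_{\varepsilon,i}=\frac12(z^m-1)$. Multiply by $\varepsilon_i$, sum over $i$ and take the expectation. For an isometric representation $\pi$ on $X\in\E$ and a unit vector $v$, this gives
$$\frac h2\|\pi(\alpha(1-z^m)\beta)v\|\leq\mathbb E\Big\|\pi(\alpha b_\varepsilon)\sum_{i=1}^h\varepsilon_i\pi(a_i\beta)v\Big\|+\frac h8\leq\tau h^{1/p}+\frac h8.$$
Here we used that $\pi(\alpha b_\varepsilon)$ is a contraction, and then the type inequality. Now divide by $h/2$.
\end{proof}

\begin{lemma}\label{gain}
Let $z$ be a $k$-fold commutator with $k\geq h$. Put $r=\lfloor k/h\rfloor$, $M=4^r$ and $L=16(1+hM)$. Let $\alpha=U_L(a_1,\dots,a_{rh})$ and $\beta=U_L(b_1,\dots,b_{rh})$. Then there are $\mu,\mu'\in\mathbb R[G]$ with
$$\alpha(1-z)\beta=\mu(1-z)+\mu'(1-z^M),\qquad\|\mu\|_\E\leq2^{-r},\quad\|\mu'\|_\E\leq2^{-r}.$$
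\end{lemma}

\begin{proof}
Divide the indices into $r$ blocks of size $h$, and let $\alpha_l,\beta_l$ be the measures of Lemma \ref{oneblock} for the $l$-th block. Elements from different blocks commute. Hence $\alpha\beta=T_1\cdots T_r$, where $T_l=\alpha_l\beta_l$.

Let $Z=\frac1M\sum_{m=0}^{M-1}z^m$, which commutes with all these measures. By Lemma \ref{oneblock}, $\|T_l(1-Z)\|_\E\leq\frac12$. So $\mu=\alpha\beta(1-Z)^r=\prod_lT_l(1-Z)$ has $\|\mu\|_\E\leq2^{-r}$. Next,
$$1-(1-Z)^r=\sum_{j=0}^{r-1}(1-Z)^jZ,\qquad Z(1-z)=\frac{1-z^M}M.$$
The identity therefore holds with $\mu'=\frac1M\alpha\beta\sum_{j<r}(1-Z)^j$, and $\|\mu'\|_1\leq2^r/M=2^{-r}$.
\end{proof}

For finite groups this yields a bound on angles.

\begin{proposition}\label{finiteangle}
Let $A,B,H$ be abelian subgroups of a finite group, such that $A$ normalizes $H$ and $B\leq H$. Suppose that $H=\langle B,z_1,\dots,z_s\rangle$, where each $z_t$ is an involution and is a $k$-fold commutator of $(A,\langle B,z_1,\dots,z_{t-1}\rangle)$. If $k\geq h$, then
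$$\cos_\E(A,B)\leq2s\,2^{-\lfloor k/h\rfloor}.$$
\end{proposition}

\begin{proof}
Let $H_t=\langle B,z_1,\dots,z_t\rangle$. By induction $H_t\leq\langle A,B\rangle$. Hence $\langle A,B\rangle=AH$ and $P_{\langle A,B\rangle}=P_AP_H=P_HP_A$. Since $P_{H_t}=\frac12(1+z_t)P_{H_{t-1}}$,
$$P_AP_B-P_AP_H=\frac12\sum_{t=1}^sP_A(1-z_t)P_{H_{t-1}}.$$
The measures of Lemma \ref{gain} for $z_t$ satisfy $P_A\alpha=P_A$ and $\beta P_{H_{t-1}}=P_{H_{t-1}}$. So each summand has seminorm at most $4\cdot2^{-\lfloor k/h\rfloor}$. The product in the other order is handled in the same way, by the symmetry of the definition.
\end{proof}

\section{Robust Banach property (T)}

Throughout this section $R$ is generated by $t_0=1,t_1,\dots,t_m$, and $G=St_n(R)$ with $n\geq3h$. Root subgroups may be infinite, so we replace averaging over subgroups by averaging over boxes. The goal is one finitely supported measure that halves displacements.

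\subsection{A generating set}

Let $V=\Z^{m+1}$. We map $V$ to $R$ by $(c_l)\mapsto\sum c_lt_l$, and regard $\Z$ as the first coordinate of $V$. Partition $\{1,\dots,n\}$ into blocks $I_1,I_2,I_3$, each of size at least $k=\lfloor n/3\rfloor$. For distinct blocks $I,J$ and a matrix $\xi\in V^{I\times J}$ put
$$x(\xi)=\prod_{i\in I,\,j\in J}x_{ij}(\xi_{ij}).$$
The factors commute, so $x$ is a homomorphism on $V^{I\times J}$. Define the lattices
$$\Lambda_1=\Z^{I_1\times I_2},\qquad\Lambda_2=\Z^{I_2\times I_3},\qquad\Lambda_3=V^{I_3\times I_1}.$$

For a lattice $\Lambda=\Z^d$, let $\Lambda(Q)$ be the box of points whose coordinates lie in $[-Q,Q]$. Let $\omega(\Lambda,Q)$ be the image under $x$ of the uniform measure on this box. It is symmetric, and
\begin{equation}\label{folner}
\|x(\xi)\,\omega(\Lambda,Q)-\omega(\Lambda,Q)\|_1\leq dQ'/Q\qquad\text{for }\xi\in\Lambda(Q').
\end{equation}
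Let $N$ be a large integer, and put
$$S=x(\Lambda_1(N))\cup x(\Lambda_2(N))\cup x(\Lambda_3(N)).$$

\begin{lemma}\label{length}
The symmetric set $S$ generates $G$. There is an absolute constant $C_1$ such that $|x_{ij}(y)|_S\leq C_1$ for all $i\neq j$ and all $y\in V(N^{12})$.
\end{lemma}

\begin{proof}
First let $y\in V(N)$. Choose distinct indices $i=i_0,i_1,\dots,i_\ell=j$, with $3\leq\ell\leq5$, whose blocks follow the cycle $I_1\to I_2\to I_3\to I_1$. At least one step goes from $I_3$ to $I_1$. Label one such step by $y$ and all other steps by $1$. The corresponding root elements lie in $S$, and their iterated commutator is $x_{ij}(y)$.

Any $y\in V(N^{12})$ equals $\sum_{e=0}^{11}N^ey_e$ with $y_e\in V(N)$. The bound now follows from $x_{ij}(Ny')=[x_{il}(N),x_{lj}(y')]$. Finally, the elements $x_{ij}(t_l)$ generate $G$.
\end{proof}

Fix an affine isometric action of $G$ on a space $X\in\E$, and a point $v\in X$. Call $x(\xi)$ a \emph{block element} if all entries of $\xi$ lie in $V(N^{12})$. By Lemma \ref{length}, a product of at most ten block elements moves $v$ by at most
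$$D=10C_1n^2\delta_S(v).$$
We shall apply \eqref{trivial} only to measures supported on such products. The symbol $o(1)$ denotes a quantity that depends only on $n,m,h,N$ and tends to $0$ as $N\to\infty$. We put $r=\lfloor k/h\rfloor$.

\subsection{Almost commutation of two averages}

\begin{lemma}\label{commute}
Let $1\leq s<s'\leq3$. Let $e_1,e_2,e_3$ be positive integers with $e_1+e_2+2\leq e_3\leq12$. Put $\alpha=\omega(\Lambda_s,N^{e_1})$ and $\beta=\omega(\Lambda_{s'},N^{e_3})$, and let $g\in x(\Lambda_{s'}(N^{e_2}))$. Let $\nu$ be a probability measure supported on products of at most four block elements. Then
$$\|(1-g)\alpha\beta\nu\,v\|\leq\theta D,\qquad\text{where }\theta=8n2^{-r}+o(1).$$
\end{lemma}

\begin{proof}
Assume first that $(s,s')$ is $(1,2)$ or $(2,3)$. Then $\Lambda_s=\Z^{I\times J}$ and $\Lambda_{s'}=W^{J\times I'}$, where $I,J,I'$ are the three blocks and $W$ is $\Z$ or $V$. Put $\Lambda'=W^{I\times I'}$. The group $x(\Lambda')$ commutes with $x(\Lambda_s)$ and with $x(\Lambda_{s'})$, and
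$$[x(\xi),x(\eta)]=x(\xi\eta)\qquad(\xi\in\Lambda_s,\ \eta\in\Lambda_{s'}).$$
Let $e=e_1+e_2+1$ and $\zeta=\omega(\Lambda',N^e)$. We assume $N\geq L$, where $M$ and $L$ are as in Lemma \ref{gain}.

\textbf{Step 1:} \emph{$\|(1-g)\alpha\zeta\beta\|_1=o(1)$.} Write $g=x(\eta)$. For $\xi\in\Lambda_s(N^{e_1})$,
$$g\,x(\xi)\,\zeta\beta=x(\xi)\cdot\big(x(-\xi\eta)\zeta\big)\cdot(g\beta).$$
Here $\xi\eta\in\Lambda'(nN^{e-1})$ and $e_2<e_3$. By \eqref{folner}, the last two factors are within $o(1)$ of $\zeta$ and $\beta$. Now average over $\xi$.

\textbf{Step 2:} \emph{$\|\alpha(1-\zeta)\beta\nu\,v\|\leq(4n2^{-r}+o(1))D$.} The measure $\zeta$ is a product of $|I|\leq n$ commuting measures, one for each row. By telescoping, $\alpha(1-\zeta)\beta\nu$ is a sum of at most $n$ averages of expressions $\alpha(1-z)\beta\nu'$. In each of them $\nu'$ is a block element times $\nu$, and
$$z=\prod_{j\in I'}x_{ij}(y_j),\qquad i\in I,\quad y_j\in W(N^e).$$
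Such a $z$ is a $k$-fold commutator. Indeed, for $l\in J$ take
$$a_l=x_{il}(1),\qquad b_l=\prod_{j\in I'}x_{lj}(-y_j).$$
Let $\alpha',\beta'$ be the measures that Lemma \ref{gain} gives for these elements. They are supported on $x(\Lambda_s(L))$ and $x(\Lambda_{s'}(LN^e))$. Since $e_1\geq1$ and $e_3>e$, \eqref{folner} gives $\|\alpha\alpha'-\alpha\|_1=o(1)$ and $\|\beta'\beta-\beta\|_1=o(1)$. Therefore
\begin{align*}
\|\alpha(1-z)\beta\nu'v\|&\leq\|\alpha\alpha'(1-z)\beta'\beta\nu'v\|+o(1)D\\
&\leq2^{-r}\|(1-z)\beta\nu'v\|+2^{-r}\|(1-z^M)\beta\nu'v\|+o(1)D\\
&\leq(4\cdot2^{-r}+o(1))D.
\end{align*}
The last line uses \eqref{trivial} and the fact that $z^M$ is a block element.

\textbf{Step 3:} Write $(1-g)\alpha\beta\nu=(1-g)\alpha(1-\zeta)\beta\nu+(1-g)\alpha\zeta\beta\nu$. By Step 2, the first term contributes at most $(8n2^{-r}+o(1))D$. By Step 1, the second contributes $o(1)D$.

If $(s,s')=(1,3)$, take $\Lambda'=V^{I_3\times I_2}$. Now $[x(\eta),x(\xi)]=x(\eta\xi)$, and the same proof works with columns in place of rows. For $z=\prod_{i\in I_3}x_{ij}(y_i)$ one uses $a_l=x_{lj}(1)$ and $b_l=\prod_{i\in I_3}x_{il}(y_i)$, with $l\in I_1$.
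\end{proof}

\subsection{The contraction}

Define
$$\alpha_1=\omega(\Lambda_1,N^2),\quad\alpha_2=\omega(\Lambda_2,N^5),\quad\alpha_3=\omega(\Lambda_3,N^{12}),\qquad f=\alpha_1\alpha_2\alpha_3\alpha_2\alpha_1.$$
This is a symmetric, finitely supported probability measure.

\begin{proposition}\label{contraction}
There is an absolute constant $C_2$ with the following property. If $n\geq n_0:=\lceil C_2h\log h\rceil$ and $N\geq N_0(n,m,h)$, then
$$\delta_S(fv)\leq\tfrac12\delta_S(v)$$
for every affine isometric action of $G$ on a space $X\in\E$ and every $v\in X$.
\end{proposition}

\begin{proof}
We bound $\|(1-g)fv\|$ for $g\in S$.

If $g\in x(\Lambda_1(N))$, it is $o(1)D$ by \eqref{folner}.

If $g\in x(\Lambda_2(N))$, it is at most $\theta D$ by Lemma \ref{commute}, applied with $(s,s')=(1,2)$ and $(e_1,e_2,e_3)=(2,1,5)$.

Let $g\in x(\Lambda_3(N))$. Put $\gamma=\omega(\Lambda_3,N^5)$ and $\nu=\alpha_2\alpha_3\alpha_2\alpha_1$. Apply Lemma \ref{commute} with $(s,s')=(2,3)$ and $(e_1,e_2,e_3)=(5,5,12)$ to each element in the support of $\gamma$. This gives $\|(1-\gamma)\nu v\|\leq\theta D$. The same lemma with $(s,s')=(1,3)$ and $(e_1,e_2,e_3)=(2,1,5)$ gives $\|(1-g)\alpha_1\gamma\nu v\|\leq\theta D$. Since
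$$(1-g)f=(1-g)\alpha_1(1-\gamma)\nu+(1-g)\alpha_1\gamma\nu,$$
we obtain $\|(1-g)fv\|\leq3\theta D$.

In all cases,
$$\delta_S(fv)\leq\big(240C_1n^32^{-r}+o(1)\big)\delta_S(v).$$
As $r\geq\frac n{3h}-1$, the first term in the bracket is at most $\frac14$ for $n\geq C_2h\log h$. It remains to take $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\ell$ be the largest word length in the support of $f$. By Proposition \ref{contraction},
$$\|f^{j+1}v-f^jv\|\leq\ell\,\delta_S(f^jv)\leq\ell2^{-j}\delta_S(v).$$
So $f^jv$ converges to a fixed point $v_\infty$, and
\begin{equation}\label{distance}
\|v-v_\infty\|\leq2\ell\,\delta_S(v).
\end{equation}
Robust property (T) follows from Proposition \ref{appendixprop} with $C=1$. Both properties pass to the quotient $EL_n(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Given $p,\tau,C$, write $R=M_k(R')$ with $nk\geq n_0(p,C\tau)$. The ring $R'$ is generated by the entries of the generators of $R$. By \eqref{morita}, $EL_n(R)$ is a quotient of $St_{nk}(R')$. Theorem \ref{thmA} gives the fixed point property. Propositions \ref{contraction} and \ref{appendixprop} give the Kazhdan projection.
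\end{proof}

\section{Applications to finite groups}

For a finite group $G$ and a subset $S$, let $\Delta(G,S)$ be the least $K$ such that
$$\delta_G(v)\leq K\delta_S(v)$$
for all isometric linear representations on spaces in $\E$ and all vectors $v$. Applying this to right translation on $\ell_2(G;X)$ gives \eqref{poincare} with constant $\Delta(G,S)^2$. So our task is to bound $\Delta$.

We shall use the triangle inequality in the following form. Suppose that every element of $G$ is a product of $c$ elements of subgroups $G_i$, and that $\Delta(G_i,S_i)\leq K$ for all $i$. Then $\Delta(G,\bigcup S_i)\leq cK$.

Below, \emph{bounded} means bounded in terms of $p$ and $\tau$ only. The generating sets never depend on $p$ or $\tau$.

\subsection{Special linear groups and their powers}

\begin{proposition}\label{powers}
Let $t\geq1$ and $1\leq b\leq q^{4^t}$. The direct power $G=SL_{3\cdot2^t}(\F_q)^b$ has a symmetric generating set $S$ with $|S|\leq108$, such that $\Delta(G,S)$ is bounded once $t\geq t_0(p,\tau)$.
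\end{proposition}

\begin{proof}
We have $G=EL_3(R)$ for $R=M_{2^t}(\F_q)^b$. Identify $\F_q^{2^t}$ with $(\F_q^2)^{\otimes t}$. Let $Y\subset R$ consist of the following elements:
\begin{itemize}
\item the identity, and a scalar that generates $\F_q$ as a ring;
\item the four matrix units acting on the first tensor factor;
\item the cyclic shift $\sigma$ of the tensor factors, and $\sigma^{-1}$;
\item one $b$-tuple of pairwise distinct matrices.
\end{itemize}
All but the last are embedded diagonally, and they generate the diagonal copy of $M_{2^t}(\F_q)$. The entries of the last element separate the $b$ coordinates, so $Y$ generates $R$. Let $S=\{e_{ij}(y)^{\pm1}:y\in Y,\ 1\leq i\neq j\leq3\}$.

Fix $t_0\geq1$ with $n:=3\cdot2^{t_0}\geq n_0$, and let $t\geq t_0$. Let $E_{ac}$ be the matrix units acting on the first $t_0$ tensor factors. They are monomials of bounded length in $Y$. They identify $R$ with $M_{2^{t_0}}(R')$, where $R'$ is generated by the boundedly many entries $y_{ac}$ of the elements $y\in Y$. By \eqref{morita}, $G$ is a quotient of $St_n(\Z\langle t_1,\dots,t_m\rangle)$ with $m$ bounded, where the variables are sent to these entries.

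An elementary matrix of $EL_n(R')$ with entry $y_{ac}$ outside the diagonal blocks has the form $e_{ij}(E_{a'a}\,y\,E_{cc'})$. It is thus an iterated commutator of bounded length in $S$. The same holds for the entry $1$, and a position inside a diagonal block needs one more commutator. Hence the generating set of Proposition \ref{contraction} is mapped to words of bounded length in $S$. Now apply \eqref{distance}.
\end{proof}

\begin{corollary}\label{SL}
Let $n\geq24$ and $1\leq b\leq q^n$. The group $G=SL_n(\F_q)^b$ has a symmetric generating set $S$ with $|S|\leq648$, such that $\Delta(G,S)$ is bounded once $n\geq n_1(p,\tau)$.
\end{corollary}

\begin{proof}
Choose $n'=3\cdot2^t$ with $n'\leq n<2n'$. Then $t\geq3$, so $n\leq4^t$. Split $\{1,\dots,n\}$ into four intervals of size at most $n'/2$. For each pair of intervals, choose a set of $n'$ coordinates that contains both. This gives six copies of $SL_{n'}(\F_q)^b$ in $G$.

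A unitriangular matrix is a product of at most ten matrices, each supported on one diagonal or off-diagonal block. Every matrix in $SL_n(\F_q)$ is a product of four unitriangular matrices, alternately upper and lower \cite{VSS}. So every element of $G$ is a product of $40$ elements of the six subgroups, and Proposition \ref{powers} applies.
\end{proof}

\subsection{Alternating groups of degree $8^k$}

Let $k\geq24$ and $\Omega=\F_2^k\times\F_2^k\times\F_2^k$, with points $(u,v,w)$. A formula such as $u\mapsto u+Av$ denotes the permutation of $\Omega$ that leaves the other coordinates unchanged. Consider the abelian groups
$$K_1=\{u\mapsto u+Av\},\qquad K_2=\{v\mapsto v+Aw\},\qquad K_3=\{w\mapsto w+Q(u)\}.$$
Here $A$ runs over the $k\times k$ matrices, and $Q$ over the polynomial maps of degree at most $2$.

These groups generate $\Alt(\Omega)$. To see this, note that each of them is generated by permutations involving at most three coordinates, and these are even. The linear maps among them generate $SL_{3k}(\F_2)$. By conjugation we then obtain all NOT, CNOT and Toffoli gates, that is, all maps which add to one coordinate a product of at most two other coordinates. These gates generate all even permutations \cite{SPMH}.

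\begin{lemma}\label{altangle}
If $k>h$, then $\cos_\E(K_i,K_j)\leq6k^3\,2^{-\lfloor(k-1)/h\rfloor}$ for $i\neq j$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{finiteangle} with $A=K_i$ and $B=K_j$, where $i<j$. In each case there are at most $3k^3$ involutions $z$.

For $(K_1,K_2)$, let $H$ consist of the maps that add linear functions of $w$ to $u$ and $v$. The involutions are $z:u_a\mapsto u_a+w_c$. For $1\leq l\leq k$ take
$$a_l:u_a\mapsto u_a+v_l,\qquad b_l:v_l\mapsto v_l+w_c.$$

For $(K_2,K_3)$, let $H$ consist of the maps that add polynomials in $u$ of degree at most $2$ to $v$ and $w$. The involutions are $z:v_a\mapsto v_a+y(u)$, where $y$ is a monomial of degree at most $2$. Take
$$a_l:v_a\mapsto v_a+w_l,\qquad b_l:w_l\mapsto w_l+y(u).$$

For $(K_1,K_3)$, let $H=\{w\mapsto w+Q(u,v):\deg Q\leq2\}$. The involutions are $z:w_a\mapsto w_a+v_cy$. We list first those with $y=1$, then those with $y=u_d$, and last those with $y=v_d$, $d\neq c$. Take
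$$a_l:u_l\mapsto u_l+v_c,\qquad b_l:w_a\mapsto w_a+u_ly,$$
omitting $l=d$ when $y=u_d$. If $y=1$ or $y=u_d$, then $b_l\in K_3$. If $y=v_d$, then $b_l$ appears earlier in the list.

In all three cases $H$ is abelian and normalized by $A$. Direct substitution shows that the $a_l,b_l$ exhibit $z$ as a $(k-1)$-fold commutator.
\end{proof}

\begin{proposition}\label{alt}
The group $\Alt(\Omega)$ has a symmetric generating set $S$ with $|S|\leq1297$, such that $\Delta(\Alt(\Omega),S)$ is bounded once $k\geq k_0(p,\tau)$.
\end{proposition}

\begin{proof}
Let $G=\Alt(\Omega)$. For large $k$, Lemma \ref{altangle} and Theorem \ref{angle} apply. Since $P_G(1-T)=0$, every vector $\psi$ of an isometric representation on a space in $\E$ satisfies
$$\|\psi-P_G\psi\|\leq\sum_{j\geq0}\|(T^j-P_G)(1-T)\psi\|\leq\frac{C_0}{1-\rho}\,\delta_{K_1\cup K_2\cup K_3}(\psi).$$
It remains to control the three subgroups by boundedly many elements.

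The groups $K_1$ and $K_2$ lie in $G_1=SL_{3k}(\F_2)$. Let $G_2\cong SL_k(\F_2)^{2^k}$ be the group of maps $w\mapsto\lambda(u)w$, where $\lambda:\F_2^k\to SL_k(\F_2)$ is arbitrary. Both groups are perfect, so they lie in $G$. Let $\kappa$ be the translation of $w$ by a fixed nonzero vector $e$.

For $\lambda\in G_2$, the commutator $[\lambda,\kappa]$ is the map $w\mapsto w+(\lambda(u)e+e)$. The vector $\lambda(u)e+e$ can be prescribed arbitrarily in $\F_2^k\setminus\{e\}$, independently for each $u$. Every vector is a sum of two vectors different from $e$. So every element of $K_3$ is a product of two such commutators.

Let $S$ consist of $\kappa$ and the generating sets of $G_1$ and $G_2$ from Corollary \ref{SL}. Then $S$ generates $G$, and $\delta_{K_i}(\psi)$ is at most a bounded multiple of $\delta_S(\psi)$ for each $i$.
\end{proof}

\subsection{Construction of Banach expanders}

\begin{proof}[Proof of Theorem \ref{thmC}]
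Let $N\geq8^{24}$ and choose $k$ with $8^k\leq N<8^{k+1}$. Split $\{1,\dots,N\}$ into $32$ parts of size at most $8^k/4$. For each of the $496$ pairs of parts, choose a set $Y$ of size $8^k$ that contains both parts and the points $1,2$.

Every permutation is a product of two involutions. Grouping the transpositions of each involution according to the parts they meet, we write it as $g=g_1\cdots g_c$. Here $c\leq992$, and each $g_i$ is supported on one of the sets $Y$. Suppose that $g$ is even. Let $\epsilon_i\in\{0,1\}$ be the parity of $g_1\cdots g_i$, so that $\epsilon_0=\epsilon_c=0$. Then
$$g=\prod_{i=1}^c(1\,2)^{\epsilon_{i-1}}\,g_i\,(1\,2)^{\epsilon_i},$$
and each factor lies in one of the groups $\Alt(Y)$.

Let $S_G$ be the union of the sets that Proposition \ref{alt} gives for these $496$ groups. For $\Sym(N)$, add the transposition $(1\,2)$. For $N<8^{24}$, take any two generators and their inverses. Then $\Delta(G,S_G)$ is bounded for $k\geq k_0(p,\tau)$. Only finitely many groups remain, and each has finite $\Delta$.

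For the classical groups we use a theorem of Nikolov \cite{Ni}. It says that each finite simple classical group is a product of at most $c_0$ conjugates of a subgroup which is a quotient of some $SL_n(\F_q)$. Here $c_0$ is an absolute constant, and $n$ tends to infinity with the rank. When $n\geq24$, take the union of the corresponding conjugates of the set from Corollary \ref{SL}. Otherwise take any two generators and their inverses. This bounds $\Delta$ in all large ranks.
\end{proof}

\appendix
\section{From contraction to Kazhdan projections}

The following is a version of de la Salle's local characterization of Kazhdan projections \cite{Sa1}. We include the short proof.

\begin{proposition}\label{appendixprop}
Let $G$ be generated by a finite symmetric set $S$, and let $C\geq1$. Let $f$ be a symmetric, finitely supported probability measure on $G$. Suppose that $\delta_S(fv)\leq\frac12\delta_S(v)$ for all affine isometric actions on spaces in $\T(p,C\tau)$ and all points $v$. Then $G$ has a Kazhdan projection for $\mathcal F(\T(p,\tau),s,C)$, for some $s>0$.
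\end{proposition}

\begin{proof}
Choose $j$ with $C2^{-j}\leq\frac14$ and put $F=f^j$. We claim that there is $s>0$ such that
$$\delta_S(\pi(F)v)\leq\tfrac12\delta_S(v)$$
for all $\pi\in\mathcal F(\T(p,\tau),s,C)$ and all vectors $v$.

Otherwise there are $\pi_l\in\mathcal F(\T(p,\tau),1/l,C)$ and vectors $v_l$ with $\delta_S(v_l)=1$ and $\delta_S(\pi_l(F)v_l)>\frac12$. The ultraproduct $\pi$ of the $\pi_l$ acts on a space in $\T(p,\tau)$, and $\|\pi(g)\|\leq C$ for all $g$. Together with the cocycle $g\mapsto(\pi_l(g)v_l-v_l)_l$, it defines an affine action in which the origin $o$ satisfies $\delta_S(o)=1$ and $\delta_S(Fo)\geq\frac12$.

This action is isometric for the norm $\|y\|'=\sup_g\|\pi(g)y\|$. We have $\|y\|\leq\|y\|'\leq C\|y\|$, so the renormed space lies in $\T(p,C\tau)$. The hypothesis then gives $\delta_S(Fo)\leq C2^{-j}\leq\frac14$, a contradiction.

By the claim, $\|\pi(F^{i+1})-\pi(F^i)\|\leq C'2^{-i}$, with $C'$ independent of $\pi$. Thus $\pi(F^i)$ converges uniformly. The limit takes values in the invariant vectors, again by the claim, and it fixes each of them. So it is a projection on the invariant vectors.
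\end{proof}

\end{document}
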